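\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand\Si{\mathbf{\Sigma}}
\newcommand\V{\mathbf{V}}
\newcommand\F{\mathbb F}
\newcommand\ZZ{\mathbb Z}
\newcommand\NN{\mathbb N}
\newcommand\Fc{\mathcal F}
\newcommand\Mc{\mathcal M}
\newcommand\Rc{\mathcal R}
\newcommand\bd{\partial}
\newcommand\thens{\overset{*}{\Longrightarrow}}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}

\begin{document}
\title{Context-free subsets of groups and Schreier graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F10, 68Q45, 05C25}
\keywords{Context-free language, context-free graph, Schreier graph,
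co-context-free group, free subsemigroup}

\begin{abstract}
Ceccherini-Silberstein and Woess proved that a Schreier graph has finitely
many cone types if the labels of the closed paths at its root form a
context-free language. We extend this to paths that end in an arbitrary
finite set of vertices: their language is context-free if and only if its
minimal automaton is a context-free graph, and it is then deterministic.

For infinite sets of final vertices this fails. We determine all of those
with a context-free language when the group has no free subsemigroup of
rank two. In particular, a co-context-free group is virtually abelian or
contains such a semigroup. Thus no infinite torsion group and no group of
intermediate growth is co-context-free.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a finitely generated group. We fix a finite alphabet $\Si$ with
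an involution $a\mapsto a^{-1}$ without fixed points, and a surjective
homomorphism $\Si^*\to G$, $w\mapsto\bar w$, which respects inverses.

\begin{dfn}
A set $E\subset G$ is \emph{context-free} if $\{w\in\Si^*:\bar w\in E\}$ is
a context-free language. For a subgroup $K$, the pair $(G,K)$ is
\emph{context-free} if the set $K$ is, and \emph{co-context-free} if its
complement is. When $K$ is trivial, these terms are applied to $G$.
\end{dfn}

The choice of generators does not matter, since context-free languages are
closed under inverse homomorphisms. For this and other standard facts on
languages, see {\sc Harrison}~\cite{Ha}.

If $E$ is a union of right cosets of $K$, then it is a set $F$ of vertices
of the Schreier graph $X$ of $(G,K)$. Its language is the set $L_{o,F}$ of
labels of paths from the root $o=K$ to $F$. Identifying two vertices $x,y$
whenever $L_{x,F}=L_{y,F}$, we get the \emph{minimal automaton} $X_F$. It
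is the Schreier graph of the subgroup $\{g:gE=E\}$.

{\sc Muller and Schupp}~\cite{MS1}, with {\sc Dunwoody}~\cite{Du}, showed
that the context-free groups are the virtually free ones. In \cite{MS2}
they called a graph \emph{context-free} if it has finitely many cone types;
see \S\ref{sec:prelim}. The main theorem of {\sc Ceccherini-Silberstein and
Woess}~\cite{CW} states that $L_{o,o}$ is context-free if and only if $X$
is. {\sc Rodaro}~\cite{Ro} extended it to graphs which need not be fully
labelled, and showed that it is equivalent to ask that $L_{o,F}$ be
context-free for \emph{all} finite $F$. For a \emph{single} finite $F$, the
case of Cayley graphs is due to {\sc Herbst}~\cite{He}: a group with a
non-empty finite context-free subset is virtually free. See also
{\sc Levine}~\cite{Le}.

Among infinite sets $F$, the complement of the root has received most
attention. Co-context-free groups were introduced by {\sc Holt, Rees,
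R\"over and Thomas}~\cite{HRRT}, who proved that the polycyclic ones are
virtually abelian. Thompson's group $V$ is co-context-free by {\sc Lehnert
and Schweitzer}~\cite{LS}, and Lehnert's conjecture, as formulated by
{\sc Bleak, Matucci and Neunh\"offer}~\cite{BMN}, says that it contains all
co-context-free groups. Recently {\sc Jaspars}~\cite{Ja} and {\sc Bodart,
D'Angeli, Perego and Rodaro}~\cite{BDPR} identified the finitely generated
subgroups of $V$ as the groups acting faithfully on a finite union of
context-free Schreier graphs. In \cite{BDPR} it is deduced that they are
virtually abelian or contain a free subsemigroup. (Free subsemigroups and
free subgroups will always have rank two.) This uses the graphs, which are
not known to exist for a general co-context-free group.

We prove the following for finite sets of final vertices, with no
hypothesis on the group or the graph.

\begin{itemize}
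\item If $F$ is finite and non-empty, then $L_{o,F}$ is context-free if
and only if $X_F$ is a context-free graph. In this case $L_{o,F}$ is
deterministic (Theorem \ref{thm:finite}).
\end{itemize}

For $F=\{o\}$ we have $X_F=X$, and this is the theorem of \cite{CW}. There,
and in Cayley graphs, the two ends of the path derived from a variable of
the grammar are at bounded distance. For general $F$ they need not be,
because exchanging that path for a short one may lead to another vertex of
$F$. We get around this by a counting argument along geodesic rays.

For arbitrary sets of final vertices, we obtain the following.

\begin{itemize}
\item If $G$ has no free subsemigroup, then its context-free subsets are
precisely the finite unions of sets $\chi^{-1}(0)g$ and $\chi^{-1}(\NN)g$,
where $g\in G$, $\NN=\{0,1,\dots\}$, and $\chi$ is a homomorphism from a
subgroup of finite index to $\ZZ$. The same holds if $G$ is amenable and
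all those $\chi$ have finitely generated kernels (Theorem
\ref{thm:general}).
\item Every co-context-free group is virtually abelian or contains a free
subsemigroup. Hence none is an infinite torsion group, and none has
intermediate growth (Corollary \ref{cor:cocf}).
\item Every infinite amenable co-context-free group has a subgroup of
finite index which maps onto $\ZZ$ (Corollary \ref{cor:cocf}).
\end{itemize}

Thus the alternative of \cite{BDPR} holds for all co-context-free groups,
and Lehnert's conjecture is true for groups without free subsemigroups. To
our knowledge, this was open even for the first Grigorchuk group, whose
co-word problem is indexed by {\sc Holt and R\"over}~\cite{HR}. We do not
settle the conjecture in general. In particular, we do not decide whether
$\ZZ*\ZZ^2$ is co-context-free.

\section{Schreier graphs, cones and derivation trees}\label{sec:prelim}

A \emph{graph} will be a connected, fully deterministic, symmetric graph
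labelled by $\Si$, with a root $o$. Equivalently, it is a Schreier graph of
the free group $\F$ whose generators and their inverses make up $\Si$. We
write $x^w$ for the end of the path from $x$ with label $w$, and use the
same notation for sets of vertices or words. The \emph{height} of $x$ is
$h(x)=d(o,x)$, and $K_x$ is the stabilizer of $x$ in $\F$.

We shall often use the separation lemma of {\sc Neumann}~\cite{Ne}.

\begin{lem}\label{lem:neumann}
Let a group act on a set with finite subsets $A$ and $B$. If every point of
$A$ has infinite orbit, then some translate of $A$ is disjoint from $B$.
\end{lem}

\begin{lem}\label{lem:reduced}
Let $F\subset X$ be finite and non-empty. Then $X\to X_F$ has finite
fibres, and $F$ is a union of fibres. If $X=X_F$, there are words
$u_1,\dots,u_q$ with $\bigcap_j F^{u_j^{-1}}=\{o\}$.
\end{lem}

\begin{proof}
We have $x\in F$ if and only if $L_{x,F}$ contains the empty word, and $\F$
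permutes the fibres transitively. This gives the first statement.

Let $X=X_F$, and suppose that $x=o^v$ satisfies $L_{o,F}\subset L_{x,F}$,
that is, $vL_{o,F}\subset L_{o,F}$. Put $x_n=o^{v^n}$. The languages
$L_{x_n,F}$ increase with $n$. For $u\in L_{o,F}$, all $x_n$ lie in the
finite set $F^{u^{-1}}$, so $x_n=o$ for some $n\ge1$. Hence the languages
coincide, and $x=o$. Thus the finite sets $F^{u^{-1}}$, $u\in L_{o,F}$,
have intersection $\{o\}$, and finitely many of them suffice.
\end{proof}

Write $x\preceq y$ if the $K_x$-orbit of $y$ is finite, that is, if
$[K_x:K_x\cap K_y]<\infty$. This is an $\F$-invariant preorder. If
$x\preceq y\preceq x$, we call $x$ and $y$ \emph{commensurable.}

\begin{lem}\label{lem:height}
If $f$ is commensurable with $o$, then $|h(f^w)-h(o^w)|$ is bounded for
$w\in\Si^*$.
\end{lem}

\begin{proof}
If $v$ labels a geodesic from $o^w$ to $o$, then $f^{wv}$ lies in the
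finite $K_o$-orbit of $f$. So $h(f^w)-h(o^w)$ is bounded above. For the
other bound, use a geodesic from $f^w$ to $f$.
\end{proof}

The \emph{cones of level $n$} are the components $C$ of the subgraph
induced by $\{x:h(x)\ge n\}$. The \emph{boundary} $\bd C$ consists of the
vertices of $C$ with height $n$. The graph is \emph{context-free} if its
cones fall into finitely many isomorphism types as labelled graphs with
boundary. For $x\ne o$, let $C(x)$ be the cone whose boundary contains $x$.
An \emph{excursion} at $x$ is the label of a path in $C(x)$ from $x$ to
$\bd C(x)$.

We say that a family $\Rc$ of languages \emph{describes} $x$ if every
excursion at $x$ belongs to some $R\in\Rc$ with $|x^R|=1$. The first half
of the next proof is a variant of the comparison of cones in
\cite[\S4]{CW}.

\begin{lem}\label{lem:describe}
If a finite family $\Rc$ describes infinitely many vertices on each
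geodesic ray from $o$, then $X$ is context-free.
\end{lem}

\begin{proof}
For a described vertex $x$, record the $R\in\Rc$ for which $x^R$ is a
single vertex of $\bd C(x)$. For each of them, record whether that vertex
is $x$, and which letters lead from it out of $C(x)$. Suppose that the
described vertices $x,x'$ have the same record, and that $w$ labels paths
from $x$ in $C(x)$ and from $x'$ in $C(x')$. If one of the paths ends on
the boundary, then so does the other, the same letters lead out of the
cones at their ends, and both or neither are closed. By induction on
length, the same words label paths, resp.\ closed paths, from $x$ in $C(x)$
and from $x'$ in $C(x')$. Therefore $x^w\mapsto (x')^w$ is an isomorphism
of cones. Thus the cones of described vertices, which we call \emph{good,}
have finitely many types. Let $C_1,\dots,C_k$ represent them, and put
$C_0=X$.

The \emph{depth} of a cone inside a cone $C$ is the difference of their
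levels. If $C$ has level $n$, then $h-n$ is the distance to $\bd C$ within
$C$. So isomorphisms preserve subcones and their depths. By the hypothesis
and K\"onig's lemma, applied to the tree of geodesics from $o$, there is
$d$ such that each subcone of depth $\ge d$ in any $C_i$ lies in a good
subcone of positive depth in $C_i$. It is then isomorphic with a subcone of
smaller depth in some $C_j$. Hence every cone is isomorphic with one of the
finitely many subcones of depth $<d$ in $C_0,\dots,C_k$.
\end{proof}

We disregard the empty word and take all grammars in Chomsky normal form.
The set of variables is $\V$, and $L_T$ is the set of words derived from
$T\in\V$. A \emph{tree} is a derivation tree whose root is any variable and
whose \emph{yield} is a word in $\Si^*$. Its nodes carry variables; each
has two children or produces one letter. The \emph{size} of a node or tree
is the length of its yield. A \emph{position} in a word is a place between
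two letters or at either end. Each node occupies an interval between two
positions, its \emph{ends.} Two such intervals are nested or have no letter
in common. A tree of size $\ge m$ has a subtree with size in $[m,2m)$: take
a minimal one of size $\ge m$.

\section{Finite sets of final vertices}\label{sec:finite}

\begin{thm}\label{thm:finite}
For a finite, non-empty set $F$ of vertices of a graph $X$, the following
are equivalent.

{\rm (a)} The language $L_{o,F}$ is context-free.

{\rm (b)} The graph $X_F$ is context-free.

{\rm (c)} The language $L_{o,F}$ is deterministic context-free.
\end{thm}

We prepare the proof in a slightly wider setting. Let $F$ be finite, and
let $L$ be a context-free language with $o^L\subset F$. Fix a grammar for
$L$ in which all $L_T$ are non-empty. Choose words $y_T\in L_T$, and put
$m=\max_T|y_T|$. Read the yield of a derivation tree for a word of $L$ as a
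path from $o$. Let $\nu^-$ and $\nu^+$ be the vertices at the left and
right end of a node $\nu$. If $\nu$ has variable $T$ and is followed by the
suffix $v$, then
\begin{equation}\label{eq:node}
(\nu^-)^{L_Tv}\subset F,\qquad\text{whence}\qquad
h(\nu^-)\le m+|v|+\max\nolimits_F h\,.
\end{equation}
A \emph{link} is a triple $(x,T,x')$ with $x'\in x^{L_T}$ and
$|x^{L_T}|\le|F|$. At most $\Delta=|\V|\,|F|$ links start at any vertex
$x$. By \eqref{eq:node}, each node gives a link $(\nu^-,T,\nu^+)$.

Call a word $t$ \emph{admissible} if $L_{o,o}\,t\subset L$, and put
$c(t)=m+|t|+\max_Fh$. A \emph{test} is a triple $(p,w,s)$, where $p$ labels
a geodesic from $o$ to some $x\ne o$, the word $w$ is an excursion at $x$
with $|w|\ge2$, and $s$ labels a geodesic from $x^w$ to $o$. Thus
$|p|=|s|=h(x)$. For each test and each admissible $t$, fix a derivation
tree of $pwst$. Let $\nu_0$ be its lowest node which covers $w$. Its yield
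is $p'ws'$, where $p'$ is a suffix of $p$ and $s'$ a prefix of $st$. If $T$
is its variable, then
\begin{equation}\label{eq:R}
R=\{u:p'us'\in L_T\}\qquad\text{satisfies}\qquad
w\in R\quad\text{and}\quad x^{Rs}\subset F^{t^{-1}}.
\end{equation}
The right child of $\nu_0$ starts in $C(x)$, so \eqref{eq:node} gives
$|s'|\le c(t)$. It also shows that every node which starts on $s$ has size
at most $c(t)$.

We call $|p'|$ the \emph{overhang} of the test for $t$. For given $t$,
tests with bounded overhang give only finitely many languages $R$. The
point of the following lemma is that $r$ does not depend on the $t_i$.

\begin{lem}\label{lem:count}
Let $\Phi$ be a finite set of vertices commensurable with $o$. There is an
integer $r$ with the following property. Let $t_1,\dots,t_k$ be admissible
words such that the sets $F^{t_i^{-1}}\setminus\Phi$ are pairwise disjoint.
Then there is $c$ such that each geodesic ray from $o$ has infinitely many
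initial segments $p$ for which every test $(p,w,s)$ has overhang $\le4c$
for all but at most $r$ of the $t_i$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:height}, there is an integer $m_0\ge2$ with
$|h(f^u)-h(o^u)|<m_0-m$ for all $f\in\Phi$ and $u\in\Si^*$. Put
$r=9\Delta m_0$ and $c=m_0+\max_ic(t_i)$.

Let $x_0,x_1,\dots$ be a geodesic ray from $o$. Let $a_n$ be the number of
links that start in $\{x_0,\dots,x_n\}$ and end at a height in $[n-3c,n]$.
Each link is counted for at most $4c$ values of $n$. Thus
$a_0+\dots+a_{N-1}\le4c\Delta N$ for all $N$, and $a_n\le5c\Delta$ for
infinitely many $n$. Fix such an $n$ and a test $(p,w,s)$, where $p$ labels
the ray up to $x_n$.

In any of the $k$ trees of this test, call a node $\nu$ \emph{steep} if it
ends on $s$ at height $\ge n-3c$ and either
\begin{itemize}
\item it starts on $p$ at height $<n-4c$, or
\item it starts on $s$ and has size $\ge m_0$.
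\end{itemize}
In both cases $|h(\nu^-)-h(\nu^+)|\ge m_0$. Suppose that $\nu$ is steep,
has variable $T$, and lies in the tree for $t_i$. Let $s''$ be the suffix
of $s$ with length $h(\nu^+)$. By \eqref{eq:node}, the vertex
$f=(\nu^-)^{y_Ts''}$ is in $F^{t_i^{-1}}$. The word $(s'')^{-1}$ leads from
$o$ to $\nu^+$, and from $f$ to a vertex within distance $m$ of $\nu^-$.
Hence $f\notin\Phi$. Since the link of $\nu$ determines $f$, it determines
$i$. The heights of $\nu^\pm$ then determine both ends of $\nu$, and so the
node itself.

Thus distinct steep nodes have distinct links, even if they are in
different trees. There are at most $a_n$ of the first kind and at most
$4c\Delta$ of the second kind. Their total number is at most $9c\Delta$.

Now suppose that the overhang for $t_i$ exceeds $4c$, so that $n>4c$. The
node $\nu_0$ ends on $s$ at height $\ge n-c$. Follow its ancestors for as
long as they end on $s$ at height $\ge n-3c$. All of them are steep. Each
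subtree attached on the right has size $\le c$, so the last of these nodes
ends at height $<n-2c$. The subtrees attached on the right up to that point
therefore have total size $>c$. If one of them has $j$ nodes of size
$\ge m_0$, then deleting those nodes leaves $j+1$ trees of size $<m_0$. So
its size is less than $(j+1)m_0$, while together with its parent it
supplies $j+1$ steep nodes. Hence the tree for $t_i$ has at least $c/m_0$
steep nodes. This can happen for at most $9\Delta m_0=r$ indices.
\end{proof}

\begin{lem}\label{lem:cover}
Suppose that there is a homomorphism $\pi:X\to Y$ of rooted graphs with
finite fibres, where $Y$ is context-free. Then for each admissible $t$, the
overhangs of all tests are bounded.
\end{lem}

\begin{proof}
Lifting geodesics, we find $h(\pi x)\le h(x)\le h(\pi x)+c_1$ for all $x$,
where $c_1$ is the largest height in the fibre of the root. Consider a test
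with $|p'|>c(t)$. Then $|s'|<|p'|\le|s|$. So the path from $x=\nu_0^-$ with
label $p'ws'$ never goes below height $h(x)$, and it gains at least
$|p'|-c(t)$ in height. Its image lies in a cone $C$ of $Y$ with level
$\max\{0,h(x)-c_1\}$, and $\pi x$ is within distance $c_1$ of $\bd C$.

The pairs $(C,\pi x)$ that arise have finitely many isomorphism types. Let
$T$ be the variable of $\nu_0$, and consider the set of ends of all paths
\emph{in $C$} that start at $\pi x$ and have their label in $L_T$. It
depends only on $T$ and the type of $(C,\pi x)$. It is finite, being
contained in $\pi(x^{L_T})$. So it lies within a distance $c_2$ of $\pi x$
which is independent of the test. Thus $|p'|\le c(t)+c_1+c_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that $X=X_F$. If $X$ is context-free, the proof of
\cite[Theorem 4.2]{CW} gives a deterministic pushdown automaton which
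accepts $L_{o,y}$ for any $y$ in a prescribed finite set, where only the
final state depends on $y$. Using all $y\in F$, we get (c). As (c) implies
(a), it remains to deduce (b) from (a). Let $L=L_{o,F}$.

\smallskip\noindent
\emph{Step 1. A context-free quotient.} Let $F_0$ be a commensurability
class of $F$ which is maximal in $F$ with respect to $\preceq$. Put
$Y=X_{F_0}$. The projection $\pi:X\to Y$ has finite fibres. So it enlarges
stabilizers by a finite index, and $x\preceq y$ if and only if
$\pi x\preceq\pi y$. In this step we work in $Y$, where
$$
L_{o,\pi F_0}\subset L\subset L_{o,\pi F}\,.
$$
By Lemma \ref{lem:reduced}, there are words $u_1,\dots,u_q$ such that the
sets $A_j=(\pi F_0)^{u_j^{-1}}$ have intersection $\{o\}$. All vertices of
$\Phi=\bigcup_jA_j$ are commensurable with $o$. Hence the pointwise
stabilizer $K'$ of $\Phi$ has finite index in $K_o$. By maximality of
$F_0$, each vertex of $B_j=(\pi F\setminus\pi F_0)^{u_j^{-1}}$ has infinite
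orbit under $K_o$, and so under $K'$.

Take $r$ from Lemma \ref{lem:count}, applied to $Y$, $L$, $\pi F$ and
$\Phi$. By Lemma \ref{lem:neumann}, there are words $k_{j,l}$ representing
elements of $K'$, for $1\le j\le q$ and $1\le l\le r+2$, such that the sets
$B_{j,l}=B_j^{k_{j,l}^{-1}}$ are pairwise disjoint. The words
$t_{j,l}=k_{j,l}u_j$ are admissible, and
$$
(\pi F)^{t_{j,l}^{-1}}=A_j\cup B_{j,l}\,.
$$
So Lemma \ref{lem:count} applies. Let $p$ be one of the initial segments
that it provides, $x=o^p$, and $(p,w,s)$ a test. For each $j$, there are
two values of $l$ with overhang $\le4c$. Let $R$ be the intersection of the
$2q$ corresponding languages \eqref{eq:R}. Then $w\in R$ and
$x^{Rs}\subset\bigcap_jA_j=\{o\}$, so that $|x^R|=1$. Only finitely many
$R$ occur. Together with the singletons $\{w\}$, $|w|\le1$, they describe
all those $x$. By Lemma \ref{lem:describe}, $Y$ is context-free.

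\smallskip\noindent
\emph{Step 2. Return to $X$.} By Lemma \ref{lem:reduced}, there are
finitely many words $t_j$ with $\bigcap_jF^{t_j^{-1}}=\{o\}$ in $X$. They
are admissible. By Step 1 and Lemma \ref{lem:cover}, all overhangs for them
are bounded. Intersecting the languages \eqref{eq:R} as before, we get a
finite family that describes every $x\ne o$. Lemma \ref{lem:describe} shows
that $X$ is context-free.
\end{proof}

\begin{cor}
Let $E\subset G$ be a non-empty finite union of right cosets of some
subgroup, and $K_E=\{g:gE=E\}$. Then $E$ is context-free if and only if the
pair $(G,K_E)$ is context-free.
\end{cor}

\section{Loops in derivation trees}\label{sec:loops}

When $F$ is infinite, \eqref{eq:node} tells us little. Instead, we shall
insert many words with trivial value into a given word and study how a
grammar can derive the result. In this section, the group $G$ and the
grammar are arbitrary. We write $|g|$ for the word length of $g\in G$.

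A \emph{ladder} in a tree is a descending path of positive length. If its
first and last variables are $T$ and $T'$, it gives a derivation
$T\thens uT'v$. The words $u,v$ are its \emph{sides;} they are not both
empty. The subtrees that branch off the path and produce them are its
\emph{side trees.} The ladder is a \emph{loop at $T$} if $T'=T$ and
$\bar u=\bar v=1$. Define the monoids
\begin{gather*}
P_T=\{(\bar u,\bar v^{-1}):T\thens uTv,\ u,v\in\Si^*\}\subset G\times G,\\
M_T^-=\{g:(g,1)\in P_T\},\qquad M_T^+=\{g:(1,g^{-1})\in P_T\}.
\end{gather*}
Let $\Mc$ be the finite collection of all $M_T^\pm$. If $E_T$ is the image
of $L_T$ in $G$, then
\begin{equation}\label{eq:pump}
M_T^-\,E_T\,M_T^+\subset E_T\,.
\end{equation}

A \emph{relator} is a non-empty word $z$ with $\bar z=1$. Let $\Fc(z)$ be
the set of factors of words in $(\{z\}\cup z\Si)^*$. A \emph{$z$-tree} is a
tree with yield in $\Fc(z)$. A relator $z'$ \emph{refines} $z$ if it lies
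in $(\{z\}\cup z\Si)^*z$. This relation is transitive and implies
$\Fc(z')\subset\Fc(z)$. For $w=a_1\cdots a_n$, put
$$
w[z]=za_1za_2\cdots a_nz\,.
$$

\begin{pro}\label{pro:many}
Suppose that no member of $\Mc$ contains a subgroup of finite index in $G$.
For each relator $z$ and $m\ge2$, there are a refinement $z'$ of $z$ and
$\delta>0$ such that every $z'$-tree of size $n\ge m$ has at least
$\delta n$ pairwise disjoint subtrees with sizes in $[m,2m)$.
\end{pro}

\begin{proof}
Call a ladder \emph{narrow} if all its side trees have size $<m$. We
construct $z'$ so that the sides of narrow ladders in $z'$-trees have
bounded length.

\smallskip\noindent
\emph{Step 1. The sides of a narrow loop move together.} Let $U_T$ be the
group of units of $P_T$. Let $Y_T$ be the Schreier graph of
$(G\times G,U_T)$ for the generators $(\bar a,1)$ and $(1,\bar a)$,
$a\in\Si$, and $o_T$ its root. A node with variable $T'$ on a loop at $T$
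splits the sides as $u=u_1u_2$ and $v=v_1v_2$, where $T\thens u_1T'v_2$ and
$T'\thens u_2Tv_1$. Put $\alpha=(\bar u_1,\bar v_1)$, so that
$(\bar u_1,\bar v_2^{-1})=\alpha$ and
$(\bar u_2,\bar v_1^{-1})=\alpha^{-1}$. Let $\beta$ arise in the same way
from any loop, with the same $T$ and $T'$. Joining the upper part of either
loop to the lower part of the other, we get
$\alpha\beta^{-1},\beta\alpha^{-1}\in P_T$. Thus the vertex $o_T\alpha$
depends only on $T$ and $T'$.

Consequently there is $D$ such that, in any narrow loop at any $T$, for
each prefix $u'$ of $u$ there is a prefix $v'$ of $v$ with
$$
d\bigl(o_T,o_T(\bar u',\bar v')\bigr)\le D\,.
$$
Likewise, for each $v'$ there is such a $u'$.

\smallskip\noindent
\emph{Step 2. Three relators that cannot be matched.} By hypothesis, the
orbits of $o_T$ under $G\times1$ and $1\times G$ are infinite. Regard the
disjoint union of all these orbits, for all $T$, as a $G$-set. We define
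$c_1,c_2,c_3$ in turn. Let $\Omega_i$ be the finite set of points within
distance $D+\sum_{j<i}|c_j|$ of the respective root in $Y_T$. By Lemma
\ref{lem:neumann}, there is a word $w_i$ with
$\Omega_i\bar w_i\cap\Omega_i=\emptyset$. Put $c_i=(w_iw_i^{-1})[z]$.

The sides of a narrow loop cannot be powers of cyclic shifts of $c_i$ and
of $c_j$ with $i\ne j$, even if one exponent is $0$. Indeed, consider the
non-empty side with the largest index, say $i$. All prefixes of the other
side have values of length at most $\sum_{j<i}|c_j|$. By Step 1, every
prefix of the first side moves the root into $\Omega_i$. But the values of
these prefixes include two elements $g$ and $g\bar w_i$, a contradiction.

\smallskip\noindent
\emph{Step 3. Narrow ladders are short.} Put
$$
n_0=|\V|\,\bigl(1+\max\nolimits_i|c_i|\bigr)^2,\qquad N=(2n_0+1)m,\qquad
z'=c_1^Nc_2^Nc_3^N .
$$
The yield of a $z'$-tree is a factor of a product of \emph{blocks} $c_i^N$,
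where $i$ runs cyclically through $1,2,3$. An extra letter between two
copies of $z'$ is counted with the preceding block. Number the blocks
consecutively. The \emph{phase} of a letter is its place in its copy of
$c_i$, or a special symbol if it is an extra letter.

For a node on a narrow ladder, let $\lambda$ and $\rho$ be the numbers of
the blocks containing its first and last letters. Divide the ladder into
maximal \emph{stretches} with constant $(\lambda,\rho)$. From one stretch
to the next, either $\lambda$ increases by $1$ or $\rho$ decreases by $1$.
A stretch with $\rho-\lambda\not\equiv0\pmod 3$ has at most $n_0$ nodes.
Otherwise, two of them would agree in their variables and in the phases of
their first and last letters, and would bound a loop excluded in Step 2.

If there are six or more stretches, then two consecutive ones, neither
first nor last, have $\rho-\lambda\not\equiv0\pmod 3$. Entering, traversing
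and leaving these two takes at most $2n_0+1$ steps, which remove fewer than
$N$ letters. But two of the three changes of stretch occur on the same
side, so a whole block is removed. This is impossible. Hence there are at
most five stretches, and the sides have total length at most
$n_1=10(|z'|+1)$.

\smallskip\noindent
\emph{Step 4. Counting.} Call a node \emph{big} if its size is $\ge m$.
Suppose that a $z'$-tree of size $n\ge m$ has $k$ minimal big nodes. Their
subtrees are disjoint and have sizes in $[m,2m)$. There are $k-1$ nodes
with two big children, and the remaining big nodes lie on at most $2k-1$
narrow ladders. Thus $n\le2k(m+n_1)$.
\end{proof}

\begin{cor}\label{cor:loop}
Under the same hypothesis, for each relator $z$ and $m\ge2$ there are a
refinement $z''$ of $z$ and $m'\ge m$ such that every $z''$-tree of size
$\ge m'$ contains a loop with a side tree of size $\ge m$.
\end{cor}

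\begin{proof}
Take $z'$ and $\delta$ as above, and let $b$ be the number of $g\in G$ with
$|g|\le2|z'|+1$. Choose $m'\ge m$ with $\log_2(\delta m')>|\V|\,b^2$, and
put $z''=(z')^{2m'}$. Pass to a subtree with size in $[m',2m')$. Its yield
is a factor of $z''az''$, where $a$ is a letter or empty. So its prefixes
take at most $b$ values in $G$. Some descending path contains at least
$\log_2(\delta m')$ nodes with two children of size $\ge m$. Two of these
nodes have the same variable, the same prefix value at their left ends, and
the same at their right ends. They bound the required loop.
\end{proof}

We say that a tree with root variable $T$ and yield $y$ is \emph{carried}
by a monoid $M$ \emph{at} $x\in G$ if $xE_T\bar y^{-1}x^{-1}\subset M$.

\begin{lem}\label{lem:carry}
{\rm (a)} Each side tree of a loop at $T$ is carried by $M_T^-$ or $M_T^+$.

{\rm (b)} Let a tree with yield $pys$ be carried by $M$ at $x$, where $y$
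is the yield of a subtree with root variable $T$. Then that subtree is
carried by $M$ at $x\bar p$. Moreover, $M$ contains
$(x\bar p)M_T^-(x\bar p)^{-1}$ and
$(x\bar p\bar y)M_T^+(x\bar p\bar y)^{-1}$.
\end{lem}

\begin{proof}
Replacing $y$ by $y'$ in a word $pys$ multiplies its value on the left by
$\bar p\,\bar y'\bar y^{-1}\bar p^{-1}$. Apply this to a side of the loop
for (a), and to the yield for the first part of (b). The last statement
follows from \eqref{eq:pump}.
\end{proof}

\section{Arbitrary sets of final vertices}\label{sec:general}

A \emph{virtual character} of $G$ is a homomorphism, possibly zero, from a
subgroup of finite index to $\ZZ$. We call its kernel a \emph{co-cyclic}
subgroup.

\begin{thm}\label{thm:general}
Suppose that the finitely generated group $G$ satisfies one of the
following.

{\rm (i)} It has no free subsemigroup.

{\rm (ii)} It is amenable, and its co-cyclic subgroups are finitely
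generated.

\noindent
Then $E\subset G$ is context-free if and only if it is a finite union of
sets $\chi^{-1}(0)g$ and $\chi^{-1}(\NN)g$, with virtual characters $\chi$
and $g\in G$.
\end{thm}

Co-cyclic subgroups are also finitely generated in case (i). This is well
known, see {\sc Longobardi, Maj and Rhemtulla}~\cite{LMR}; we recall the
reason. Let $\chi\ne0$, and let $\chi(t)$ generate its image. The kernel is
generated by the conjugates $k_i=t^ikt^{-i}$, $i\in\ZZ$, of finitely many
$k$. Two distinct positive words in $t$ and $kt$ are equal in $G$. They
have the same length $n$, and we may assume that they differ in their first
and in their last letters. Then $k_0\in\langle k_1,\dots,k_{n-1}\rangle$
and $k_{n-1}\in\langle k_0,\dots,k_{n-2}\rangle$. So all $k_i$ lie in
$\langle k_0,\dots,k_{n-1}\rangle$.

We start with the geometric part of the proof. A tree, with its yield read
from a given vertex of a graph, is \emph{$D$-thin} if the two ends of each
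node are at distance at most $D$. The next lemma is in the spirit of the
triangulation argument of \cite{MS1}. The use of two large cycles and free
subgroups is related to \cite[\S7]{BDPR}.

\begin{lem}\label{lem:thin}
Suppose that $G$ has no free subgroup, $H\le G$ has finite index, and $K$
is normal in $H$. Let $Y$ be the Schreier graph of $(G,K)$. Suppose that
there are an integer $D$ and a relator $z_0$ such that for every refinement
$z$ of $z_0$, there are arbitrarily large $z$-trees which are $D$-thin in
$Y$. Then $K$ is co-cyclic.
\end{lem}

\begin{proof}
We have to show that $H/K$ is virtually cyclic. Suppose not. Since it has
no free subgroup, it then has one end, by the theorem of
{\sc Stallings}~\cite{St}. It acts freely on $Y$ from the left, by
label-preserving automorphisms and with finitely many orbits. So $Y$ has
one end and contains a two-sided infinite geodesic
$\gamma=(\gamma_k)_{k\in\ZZ}$.

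\smallskip\noindent
\emph{Construction of a relator.} Put $D'=D+2|z_0|$, and let $B_1$ be the
ball of radius $2D'$ around $\gamma_0$. Join the two components of
$\gamma\setminus B_1$ by a path avoiding $B_1$. Take $n$ beyond the end of
that path, so large that the ball $B_2$ of radius $2D'$ around $\gamma_n$
misses the path and $B_1$. Then $\gamma\setminus(B_1\cup B_2)$ lies in the
unique infinite component $Y_0$ of $Y\setminus(B_1\cup B_2)$. Put
$W=Y_0\cup\gamma$.

For $\eta,\eta'\in W$ at distance $\le D'$, define $\kappa(\eta,\eta')$ in
the free group $\langle e_1,e_2\rangle$ as follows. Put
$\kappa(\gamma_k,\gamma_l)=e_1$ if $k\le0<l$, and
$\kappa(\gamma_k,\gamma_l)=e_2$ if $k\le n<l$. The reversed pairs get the
inverse values, and all other pairs get $1$. For three vertices of $W$ at
mutual distances $\le D'$,
\begin{equation}\label{eq:cocycle}
\kappa(\eta,\eta')\,\kappa(\eta',\eta'')=\kappa(\eta,\eta'')\,.
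\end{equation}
Indeed, if one term is non-trivial, all three vertices lie in the same
$B_i$, and hence on $\gamma$.

Choose $\xi\in Y_0$ in the $H$-orbit of the root. There are closed paths at
$\xi$ in $W$ along which the product of $\kappa$ is $e_1$, resp.\ $e_2$.
Their labels define a homomorphism $\langle e_1,e_2\rangle\to G$. Its
kernel is a non-trivial normal subgroup, so it contains a cyclically
reduced word $\omega$ involving both generators. We obtain a relator $r$
which labels a closed path at $\xi$ in $W$ with product $\omega$. Let $R$
be the largest distance from $\xi$ to a vertex of $B_1\cup B_2$.

\smallskip\noindent
\emph{Claim.} Suppose that the yield of a $D$-thin tree has a factor
$r[z_0]^N$ which starts at a vertex in the $H$-orbit of the root. Then at
least $2N-1$ positions outside this factor are within distance $R$ of that
vertex.

\smallskip\noindent
\emph{Proof.} We may assume that the vertex is $\xi$. Each position $j$ of
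the factor lies in a copy of $z_0$. Let $\eta_j\in W$ be the vertex where
that copy starts and ends. If a node inside the factor has ends $j,j'$,
then $d(\eta_j,\eta_{j'})\le D'$. By \eqref{eq:cocycle} and induction,
$\kappa(\eta_j,\eta_{j'})$ is the product of $\kappa$ along
$\eta_j,\dots,\eta_{j'}$. Let $j_0<\dots<j_l$ be the ends of the maximal
subtrees inside the factor. Then
$$
\kappa(\eta_{j_0},\eta_{j_1})\cdots\kappa(\eta_{j_{l-1}},\eta_{j_l})
=\omega^N .
$$
So we can select $2N-1$ of the positions $j_1,\dots,j_{l-1}$ whose vertices
$\eta_j$ are alternately within distance $D'$ of $\gamma_0$ and of
$\gamma_n$.

The node whose children meet at a selected position is not inside the
factor. Thus one of these children has its other end outside the factor.
Call that end the \emph{partner} of the selected position. The partners lie
alternately in $B_1$ and $B_2$. If two selected positions had the same
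partner, then so would all those between them, because the intervals of
nodes do not cross. As $B_1\cap B_2=\emptyset$, the partners are distinct.
This proves the Claim.

\smallskip

Let $H_0\le H$ be normal in $G$ with finite index $q$. Choose words
$w_1,\dots,w_{14q}$ whose values run cyclically through the cosets of
$H_0$, such that
\begin{equation}\label{eq:far}
d(\eta,\eta^{w_j})>R+|r[z_0]|+|w_i|+1
\qquad\text{for all }\eta\in Y\text{ and }i<j\,.
\end{equation}
This is possible by Lemma \ref{lem:neumann}: the right action of $H_0$ on
$Y$ has infinite orbits, and it suffices to consider one $\eta$ in each of
the finitely many orbits of the left action of $H$. The relator
$$
z=\prod_{i=1}^{14q}w_i[z_0]\;r[z_0]^N\;w_i^{-1}[z_0]
$$
refines $z_0$. In a word of $\Fc(z)$, the \emph{blocks} $r[z_0]^N$ have
length $\beta=N|r[z_0]|$. They are separated by words whose lengths have a
bound $b$ independent of $N$. Take $N$ so large that $\beta\ge b$.

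There is a $D$-thin $z$-tree with size in $[m,2m)$, where
$m=(2q+1)(\beta+b)$. Its yield meets at most $8q+6\le14q$ blocks, which
therefore have distinct indices $i$. It contains $2q$ consecutive complete
blocks, and so $q$ consecutive ones in the same copy of $z$. If that copy
starts at $\eta$, then one of these $q$ blocks starts at a vertex
$\eta^{w_i}$ in the $H$-orbit of the root. (For incomplete copies and
blocks, we prolong the path.) Every other block met by the yield starts at
$\eta^{aw_j}$, where $j\ne i$ and $a$ is a letter or empty. By
\eqref{eq:far}, it stays at distance $>R$ from $\eta^{w_i}$. The Claim now
gives $2N-1\le(14q+1)b$, which is false for large $N$.
\end{proof}

\begin{pro}\label{pro:cocyclic}
Let $G$ be as in Theorem \ref{thm:general}. If a grammar generates all
non-empty words with a given value $g\in G$, then some member of $\Mc$
contains a co-cyclic subgroup.
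\end{pro}

\begin{proof}
Subgroups of finite index are co-cyclic, so we may assume that Proposition
\ref{pro:many} and Corollary \ref{cor:loop} apply.

\smallskip\noindent
\emph{Step 1. Choice of the monoid.} For a relator $z$, let $\Mc(z)$
consist of those members of $\Mc$ which carry arbitrarily large $z$-trees.
There are arbitrarily large $z$-trees for every $z$, since the words
$z^nw[z]$ with $\bar w=g$ are generated. By Corollary \ref{cor:loop} and
Lemma \ref{lem:carry}(a), each $\Mc(z)$ is non-empty. Choose $z_0$ such
that $\Mc_0=\Mc(z_0)$ is minimal. Then $\Mc(z)=\Mc_0$ for all refinements
$z$ of $z_0$. Choose $m_0\ge2$ such that no member of $\Mc\setminus\Mc_0$
carries a $z_0$-tree of size $\ge m_0$.

Inclusion up to conjugacy is a preorder on $\Mc_0$. Let $M$ be a minimal
element, and consider the monoid
$$
S=\{s\in G:sMs^{-1}\subset M\}\,.
$$
For each $M'\in\Mc_0$ which has a conjugate inside $M$, minimality lets us
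fix $t_{M'}$ with $t_{M'}Mt_{M'}^{-1}\subset M'$.

Apply Corollary \ref{cor:loop} to $z_0,m_0$, obtaining $z_1,m_1$. Consider
a $z_1$-tree with size in $[m_1,2m_1)$ which is carried by $M$ at $x$. It
contains a loop, at $T$ say, with a side tree of size $\ge m_0$. By Lemma
\ref{lem:carry}, one of the monoids $M'=M_T^\pm$ is in $\Mc_0$, and
$(xb)M'(xb)^{-1}\subset M$ for some $b$ with $|b|<2m_1$. So
$xbt_{M'}\in S$. Hence there is a finite set $B_0\subset G$ such that
$x\in SB_0$ for all such trees.

\smallskip\noindent
\emph{Step 2. The monoid $S$ has positive density.} Apply Proposition
\ref{pro:many} to $z_1,m_1$, obtaining $z_2,\delta$. Put
$B=B_0\{b:|b|\le|z_2|\}$. We claim that
\begin{equation}\label{eq:dense}
\text{for each finite }A\subset G\text{ there is }x\in G\text{ with }
|xA\cap SB|\ge\delta|A|/2\,.
\end{equation}
Let $w_1,\dots,w_k$ represent the elements of $A\ne\emptyset$, and put
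$$
z=\prod_{i=1}^kw_i[z_2]\;z_2^N\;w_i^{-1}[z_2]\,.
$$
Take a $z$-tree of large size $n$ which is carried by $M$, at $x_0$ say.
Give the position after a prefix $p$ the value $x_0\bar p$. Mark the left
ends of the at least $\delta n$ subtrees provided by Proposition
\ref{pro:many}. By Lemma \ref{lem:carry}(b) and Step 1, their values are in
$SB$. If first $N$ and then $n$ are large enough, all but a proportion
$\delta/2$ of the positions lie in the blocks $z_2^N$ of complete copies of
$z$. So in some copy, at least $\delta k/2$ of the $k$ blocks contain a
marked position. If that copy starts with value $x$, then
$x\bar w_i\in SB$ for each of these blocks. This proves \eqref{eq:dense}.

The group $H$ generated by $S$ has finite index. Otherwise Lemma
\ref{lem:neumann} gives arbitrarily large sets $A$ for which the sets
$HBa^{-1}$, $a\in A$, are pairwise disjoint. Then $|xA\cap SB|\le1$ for all
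$x$, contrary to \eqref{eq:dense}.

We also have $Ss\cap Ss'\ne\emptyset$ for all $s,s'\in S$. In case (i), $s$
and $s'$ would otherwise generate a free semigroup. In case (ii), let $A$
run through a right F\o lner sequence. The averages over the sets $xA$ of
\eqref{eq:dense} accumulate at a right invariant mean $\mu$ with
$\mu(SB)>0$. Then $\mu(S)>0$, and the subsets $Ss$ and $Ss'$ of $S$ both
have measure $\mu(S)$, so they meet.

\smallskip\noindent
\emph{Step 3. Passing to the limit.} For $s,s'\in S$ we have
$s^{-1}Ms\subset(s's)^{-1}M(s's)$. By Step 2,
$$
M_\infty=\bigcup_{s\in S}s^{-1}Ms
$$
is a directed union, and so a monoid. For $t\in S$, the terms with
$s\in St$ are cofinal, so that $t^{-1}M_\infty t=M_\infty$. Thus $H$
normalizes $M_\infty$ and its group of units $K$. Each element of $K$ is
conjugate under $H$ to a unit of $M$, and those units belong to $S$. Hence
$K$ is a normal subgroup of $H$.

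Fix $x\in G$ and $T\in\V$. Consider the words $y\in L_T$ with
$xE_T\bar y^{-1}x^{-1}\subset M_\infty$. If $y,y'$ are two of them, then
$x\bar y'\bar y^{-1}x^{-1}$ and its inverse lie in $M_\infty$, so
$Kx\bar y=Kx\bar y'$. The set of these words, and the distance
$d(Kx,Kx\bar y)$ in the Schreier graph of $(G,K)$, do not change when $x$
is multiplied on the left by an element of $H$. As $\V$ and $[G:H]$ are
finite, these distances have a common bound $D$.

By Lemma \ref{lem:carry}(b), a tree carried by $M$ at $x$ is therefore
$D$-thin when read from $Kx$. Since $M\in\Mc(z)$ for all refinements $z$ of
$z_0$, and $G$ has no free subgroup, Lemma \ref{lem:thin} shows that $K$ is
co-cyclic. In particular, it is finitely generated. So $K\subset s^{-1}Ms$
for some $s\in S$, and $K=sKs^{-1}\subset M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The sets in the statement are context-free. Indeed, for $\chi:H\to\ZZ$,
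write the value of the input read so far as $xt$, with $x\in H$ and $t$ in
a finite transversal containing $g$. A pushdown automaton can keep $t$ in
its state and $\chi(x)$ on its stack.

Conversely, let $E$ be context-free, and fix a grammar for its language.
Call a variable $T$ \emph{good} if $M_T^-$ or $M_T^+$ contains a co-cyclic
subgroup, and choose one such subgroup $K_T$. Let $g\in E$. Some word with
value $g$ has a derivation which uses a good variable $T$. Otherwise we
could delete the good variables, which can only decrease the remaining
monoids, and contradict Proposition \ref{pro:cocyclic}. By \eqref{eq:pump},
$K'g\subset E$ for a conjugate $K'$ of $K_T$. A co-cyclic subgroup has only
finitely many conjugates. So there are virtual characters
$\chi_1,\dots,\chi_k$ such that $E$ is a union of right cosets of their
kernels.

Restrict the $\chi_i$ to a common domain $H$ of finite index, and put
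$\chi=(\chi_1,\dots,\chi_k)$. For each of the finitely many cosets $Hg$,
the set $E_g=\{x\in H:xg\in E\}$ is context-free in $H$, and is a union of
fibres of the $\chi_i$. Thus
$$
E_g=\bigcup_i\chi_i^{-1}(I_i),\qquad\text{where}\quad
I_i=\{n\in\chi_i(H):\chi_i^{-1}(n)\subset E_g\}\,.
$$
By Parikh's theorem, $\chi(E_g)\subset\ZZ^k$ is semilinear. Semilinear sets
are closed under differences and projections, see {\sc Ginsburg and
Spanier}~\cite{GS}. Now $I_i$ is the complement in $\chi_i(H)$ of the
$i$-th projection of $\chi(H)\setminus\chi(E_g)$. So it is a finite union
of sets $n+d\NN$ with $d\in\ZZ$. For $d=0$, the preimage of such a set is a
right translate of $\chi_i^{-1}(0)$. For $d\ne0$, it is a right translate
of the preimage of $\NN$ under the virtual character $\chi_i/d$, defined on
$\chi_i^{-1}(d\ZZ)$.
\end{proof}

\begin{cor}\label{cor:cocf}
{\rm (a)} If $G$ is as in Theorem \ref{thm:general} and $(G,K)$ is
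co-context-free, then $K$ contains a normal subgroup $N$ of $G$ with $G/N$
virtually abelian.

{\rm (b)} Every co-context-free group is virtually abelian or contains a
free subsemigroup. In particular, it is not an infinite torsion group and
does not have intermediate growth.

{\rm (c)} Every infinite amenable co-context-free group has a non-zero
virtual character.
\end{cor}

\begin{proof}
(a) Write the complement $E$ of $K$ as in the theorem. Let $H$ be a normal
subgroup of finite index inside the domains of all the characters that
occur, and $N=[H,H]$. Then $NE=E$, so $N\subset K$.

(b) Apply (a) with trivial $K$. Torsion groups and groups of subexponential
growth have no free subsemigroup.

(c) Otherwise all co-cyclic subgroups have finite index, so that (ii)
holds. By (a), the group is virtually abelian. Being infinite, it has a
non-zero virtual character after all.
\end{proof}

We close with three examples concerning the hypotheses of the two theorems.

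\begin{exa}
In Theorem \ref{thm:finite}, one cannot replace $X_F$ by $X$. The last
example of \cite{CW} gives graphs $X$ on $\ZZ\times\{0,1\}$ which are not
context-free, but are double covers of a context-free graph on $\ZZ$. If
$F$ is a fibre, then $L_{o,F}$ is context-free.
\end{exa}

\begin{exa}
Theorem \ref{thm:finite} fails for infinite $F$. Let $X$ be the standard
Cayley graph of $\ZZ^2$ and $F=X\setminus\{o\}$. This is a union of four
half planes, so $L_{o,F}$ is context-free. But $X_F=X$ is not a
context-free graph.
\end{exa}

\begin{exa}
In Theorem \ref{thm:general}, amenability alone is not enough. The
lamplighter group $(\ZZ/2\ZZ)\wr\ZZ$ is amenable and co-context-free
\cite{HRRT}, but not virtually abelian. Its base group is co-cyclic and not
finitely generated.
\end{exa}

\end{document}
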